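\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bL}{\mathbf L}
\newcommand{\bZ}{\mathbf Z}

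\begin{document}

\title[Blow-up with arbitrarily small mass]{Finite time blow-up with arbitrarily small mass for the derivative nonlinear Schr\"odinger equation with a Raman term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q55, 35B44; Secondary 35C08}
\keywords{derivative nonlinear Schr\"odinger equation, blow-up, mass threshold, solitons, self-frequency shift}

\begin{abstract}
We consider the derivative nonlinear Schr\"odinger equation on the line with the additional term $\tau\,\del_x(|u|^2)u$. The equation conserves the mass and is $L^2$-critical. When $\tau=0$ it is known to be globally well-posed for every mass. We prove that for every $\tau>0$ there are Schwartz data of arbitrarily small mass, and small in any given Sobolev norm, whose solutions blow up in finite time. The blow-up is stable. We find the blow-up time to leading order, and we show that the rate is self-similar up to a power of a double logarithm. As a consequence, in the general family of mass-conserving, scale-invariant derivative equations with self-steepening, a positive mass threshold for global existence exists exactly when the Raman term is absent.
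\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The derivative nonlinear Schr\"odinger equation
\begin{equation}\label{DNLS}
i\del_tu+\del_x^2u+i|u|^2\del_xu=0,\qquad (t,x)\in\R\times\R,
\end{equation}
is gauge equivalent to a completely integrable model for Alfv\'en waves \cite{MOMT76,KN78}. It conserves the mass $M(u)=\|u\|_{L^2}^2$. Both the equation and the mass are invariant under
\begin{equation}\label{scaling}
u(t,x)\mapsto k^{1/2}u(k^2t,kx),\qquad k>0 .
\end{equation}
For equations with these two properties one expects a mass threshold. Solutions below it should be global, and blow-up should be possible only above it. The model case is the quintic Schr\"odinger equation \cite{W82}.

For \eqref{DNLS}, global existence in $H^1(\R)$ was proved for $M<2\pi$ by N.~Hayashi and Ozawa \cite{HO92}, and for $M<4\pi$ by Wu \cite{Wu15}; see also \cite{FHI17}. The number $4\pi$ is the mass of the algebraic soliton. In his study of periodic waves, M.~Hayashi \cite{H19} discussed the conjecture that $4\pi$ is the true threshold, and stressed the problem of finding blow-up solutions on the line. Such solutions were known in the presence of a boundary \cite{Tan04,Wu13}. The conjecture turned out to be false. After the work \cite{JLPS20} in weighted spaces, Bahouri and Perelman \cite{BP22} proved global well-posedness in $H^{1/2}(\R)$ for all masses, and this was extended to $L^2(\R)$ in \cite{HKNV}. We refer to \cite{BP26} for the circle and to \cite{SWY26} for the stability of the algebraic soliton. All these results above $4\pi$ use the integrable structure.

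It is then natural to ask what remains of this picture for the other equations with the same symmetries. The polynomial nonlinearities which are invariant under phase rotations and \eqref{scaling} lead to
\begin{equation}\label{general}
i\del_tu+\del_x^2u+i\lambda_1|u|^2\del_xu+i\lambda_2u^2\del_x\bar u+\nu|u|^4u=0 .
\end{equation}
The mass is conserved if and only if
\begin{equation}\label{conserv}
\im\lambda_1=\im\lambda_2,\qquad \nu\in\R .
\end{equation}
The gauge invariant quantity $\re(\lambda_1-\lambda_2)$ measures the self-steepening. If it is nonzero and \eqref{conserv} holds, then \eqref{general} reduces to
\begin{equation}\label{main}
i\del_tu+\del_x^2u+i|u|^2\del_xu+\tau\,\del_x(|u|^2)u+\nu|u|^4u=0,\qquad \tau,\nu\in\R
\end{equation}
(see Section \ref{sec:5.3}). In fiber optics the term with $\tau$ describes intrapulse Raman scattering \cite{G86,KH87}.

When $\tau=0$, the equation \eqref{main} is Hamiltonian, and the energy shows that solutions of small mass are global \cite{O96}. Explicit thresholds are given in \cite{H21}. When $\tau\ne0$, the equation is still locally well-posed \cite{HO94,KPV98}. For $\nu=0$, data which are small in a \emph{weighted} Sobolev space give global solutions; see \cite{LS16} and the references there. Our aim is to show that, in spite of this, there is no mass threshold at all.

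\subsection{Main results}
We write $H^\infty=\bigcap_rH^r(\R)$, and $\cS$ denotes the Schwartz space. All constants may depend on $\tau$ and $\nu$.

\begin{theorem}\label{thm:1}
Let $\tau>0$ and $\nu\in\R$. There are $m_0,c_0>0$ such that for each $m\in(0,m_0)$ there is $U\in\cS$ with
\[
M(U)=m,\qquad \|U\|_{H^r}\le C_r\sqrt m\quad\text{for all }r\ge0,
\]
and with the following property. If $u_0\in H^\infty$ and $\|u_0-U\|_{H^4}\le e^{-c_0/m}$, then the solution of \eqref{main} with $u(0)=u_0$ blows up at the finite time
\begin{equation}\label{time}
T=\frac{120}{\tau m^4}\,(1+O(m)),
\end{equation}
and for $0\le t<T$,
\begin{equation}\label{rate}
\frac{1}{Cm^{3/2}}\le \sqrt{T-t}\;\|\del_xu(t)\|_{L^2}\le C\Big(\frac1m+\log\log\frac{eT}{T-t}\Big)^{3/2}.
\end{equation}
\end{theorem}

The function $U$ belongs to a family $U_\mu$ constructed in Section \ref{sec:3}. These profiles are close to small solitons:
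\[
U_\mu(x)=\sqrt2\,\mu\,e^{-ix}\sech(\mu x)+O(\mu^{3/2})\quad\text{in every }H^r .
\]
The solution stays exponentially close to this family up to the blow-up time.

\begin{theorem}\label{thm:2}
Let $u$ be as in Theorem \ref{thm:1}. There are piecewise smooth functions $\mu(t)\in(0,m/2]$, $k(t)>0$, $x(t)$ and $\theta(t)$ on $[0,T)$ such that
\[
u(t,x)=k^{1/2}e^{i\theta}\,(U_\mu+\eps)\big(t,k(x-x(t))\big),\qquad
\|\eps\|_{L^\infty}+\|\del_x\eps\|_{L^2}\le e^{-1/(C\mu)} .
\]
The center $x(t)$ has a finite limit as $t\uparrow T$, and
\begin{equation}\label{law}
\mu^4k^2=\frac{15\,(1+O(m))}{32\,\tau\,(T-t)},\qquad
\frac1\mu\le C\Big(\frac1m+\log\log\frac{eT}{T-t}\Big).
\end{equation}
\end{theorem}

For the family \eqref{general} we obtain the following criterion.

\begin{theorem}\label{thm:3}
Assume \eqref{conserv} and $\re\lambda_1\ne\re\lambda_2$. Then the following are equivalent.
\begin{enumerate}
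\item There is $m_*>0$ such that the solution of \eqref{general} exists for all $t\in\R$ whenever $u_0\in H^\infty$ and $M(u_0)<m_*$.
\item $\lambda_1$ and $\lambda_2$ are real.
\end{enumerate}
\end{theorem}

\begin{remark}
No smallness or largeness of $\tau$ is needed. In particular, the global existence theorem for \eqref{DNLS} is destroyed, even for small data, by an arbitrarily weak perturbation which keeps both the scaling and the mass conservation. To our knowledge, blow-up with arbitrarily small mass was not known before for any mass-conserving $L^2$-critical Schr\"odinger equation on the line.
\end{remark}

\begin{remark}
The map $u\mapsto\bar u(-t,-x)$ changes the sign of $\tau$. So for $\tau<0$, which is the sign occurring in an optical fiber, the blow-up takes place for negative times.
\end{remark}

Let us explain the mechanism. For a wave with carrier $e^{-ikx}$, the term $i|u|^2\del_xu$ acts like the focusing term $k|u|^2u$. Hence a soliton of small mass $4\mu$ has width about $(\mu k)^{-1}$. The momentum $P(u)=\re\int i\del_xu\,\bar u\,dx$ satisfies
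\[
\frac{d}{dt}P(u)=\tau\big\|\del_x|u|^2\big\|_{L^2}^2 .
\]
Inserting the soliton, we get $k'=\frac{16}{15}\tau\mu^4k^3$. This is Gordon's self-frequency shift \cite{G86}, but here it feeds on itself, and $k$ becomes infinite in finite time.

The difficulty is to show that the soliton survives. It is expected to radiate at every scale. The loss need not be summable, so $\mu$ may tend to zero and the old radiation may carry much more mass than the soliton. Moreover, one doubling of $k$ takes about $\mu^{-2}$ periods of the soliton, and a direct energy estimate loses a factor $e^{C/\mu}$ in this time. We need a linear estimate which is uniform as $\mu\to0$.

To obtain it, we remove the potential of the cubic soliton by an explicit intertwining operator. The remaining localized terms have size $\mu$. Since the soliton accelerates, every wave drifts away from the resonant frequency and never returns. Two positive commutators turn this into a local decay estimate with constant $o(1/\mu)$, which is just enough. A homogeneous Sobolev norm then discounts the old radiation.

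Several ingredients come from earlier work. Accelerating Raman solitons of the cubic equation were studied formally and numerically in \cite{GB90,FCP10}. Truncated self-similar profiles with exponentially small errors are central in the log-log theory \cite{P01,MR06}, and norms above the scaling are used in \cite{MRS10}. The intertwining operator is a form of Kaup's squared eigenfunction expansion \cite{K90}; see \cite{CGNT07,Ma22} for its use in stability problems. One of our commutators is of the type introduced by Doi \cite{D94}. The estimate of the highest derivative combines the gauge of \cite{HO94} with a modified energy in the spirit of \cite{PTV17}.

\subsection{Related problems and remarks}
We prove only a lower bound for $\mu(t)$. We expect that $1/\mu(t)$ really grows like $\log|\log(T-t)|$. In that case the upper bound in \eqref{rate} would be the true rate, and the soliton would carry no mass into the singularity. This would require a lower bound for the radiated mass, which we do not have.

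In terms of the size $\epsilon\sim\sqrt m$ of the data, the time \eqref{time} is of order $\epsilon^{-8}$. The same time scale appears in the long time theory of Ifrim and Tataru \cite{IT24} for focusing cubic equations. The Raman term does not satisfy their reality condition, so we make no claim about the sharpness of their theorem. Finally, our method says nothing about \eqref{general} when $\re\lambda_1=\re\lambda_2$.

\subsection{Organization of the paper}
Section \ref{sec:2} contains the local theory and the operator calculus. The profiles are constructed in Section \ref{sec:3}, and the linearized flow is studied in Section \ref{sec:4}. The theorems are proved in Section \ref{sec:5}. Appendix \ref{sec:A} gives the estimate of the highest derivative.

\section{Preliminaries}\label{sec:2}

From now on $\tau>0$. We write $\|\cdot\|$ for the $L^2$ norm, $\la f,g\ra=\re\int f\bar g$, $D=-i\del$ and $\Lambda=\frac12+x\del_x$. The equation \eqref{main} reads $\del_tu=F(u)$, where
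\[
F(u)=i\del_x^2u-|u|^2\del_xu+i\tau\,\del_x(|u|^2)u+i\nu|u|^4u .
\]
We measure perturbations in the norm
\[
\|f\|_Y=\big\||D|^{1/8}f\big\|+\|\del_xf\| .
\]
Note that $\|f\|_{L^\infty}\lesssim\|f\|_Y\lesssim\|f\|_{H^1}$.

We use the following local result \cite{HO94,KPV98}; for small mass it also follows from \cite{KPV93} by scaling. There is $r_0$ such that each $u_0\in H^\infty$ gives a unique solution $u\in C([0,T_0];H^\infty)$, where $T_0>0$ depends only on a bound for $\|u_0\|_{H^{r_0}}$. The next lemma is proved in Appendix \ref{sec:A}.

\begin{lemma}\label{lem:top}
Let $r\ge4$ be an integer. Let $u\in C([0,t_*];H^\infty)$ solve \eqref{main}, with $M(u)\le1$ and $\sup_t\|u(t)\|_{H^{r-1}}\le K$. Then
\[
\|\del_x^ru(t)\|\le C_0\|\del_x^ru(0)\|+C_{r,K}(1+t),\qquad C_0:=2e^{\tau/2}.
\]
\end{lemma}

By induction on $r$, a solution with $M(u)\le1$ can be continued as long as its $H^3$ norm is bounded.

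Next, let $S^{p,q}$ be the class of symbols with
\[
|\del_\xi^j\del_y^la(y,\xi)|\le C_{j,l}\la\xi\ra^{p-j}\la y\ra^{q-l},
\]
and let $\Op(a)=a(y,D)$. We put $S^{p,-\infty}=\bigcap_qS^{p,q}$ and use three classes:
\begin{itemize}
\item $\Psi^p$ consists of the operators $\Op(a)$ with $a\in S^{p,0}$;
\item $\cR^p$ consists of the real-linear operators $v\mapsto\Op(a_1)v+\Op(a_2)\bar v$ with $a_1,a_2\in S^{p,-\infty}$;
\item $\cA^p$ consists of the symbols $a\in S^{p,0}$ with $\del_ya\in S^{p,-\infty}$.
\end{itemize}
For objects which depend on a parameter $\mu$, membership in a class always includes bounds uniform in $\mu$. We recall some standard facts \cite[Chapter 3]{NR10}. Orders add under composition, and a product with one factor in $\cR$ lies in $\cR$. Operators in $\Psi^0$ are bounded on all polynomially weighted Sobolev spaces. For $a\in\cA^p$ and $a'\in\cA^{p'}$,
\begin{equation}\label{calc}
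\Op(a)\Op(a')-\Op(aa')\in\cR^{p+p'-1},\qquad \Op(a)^*-\Op(\bar a)\in\cR^{p-1}.
\end{equation}
We introduce the dual pair of norms
\[
\|v\|_\loc=\|\la y\ra^{-1}\la D\ra^{1/2}v\|,\qquad \|g\|_*=\|\la y\ra\la D\ra^{-1/2}g\| .
\]
Then $|\la g,v\ra|\le\|g\|_*\|v\|_\loc$, and $\|Rv\|_*\lesssim\|v\|_\loc$ for $R\in\cR^1$.

\section{Almost self-similar profiles}\label{sec:3}

\subsection{Construction of the profiles}
Let $\mu>0$ be small, let $\sigma>0$, and put
\[
\beta=\sigma\mu,\qquad b=\sigma\mu^2,\qquad B=\sigma\mu^4 .
\]
We write $\cG_{k,x_0,\theta}f(x)=k^{1/2}e^{i\theta}f(k(x-x_0))$. Define functions of $t$ by
\begin{equation}\label{param}
k'=Bk^3,\quad x'=-2k,\quad \theta'=(1+\mu^2)k^2,\quad s'=k^2,
\end{equation}
with $(k,x,\theta,s)(0)=(1,0,0,0)$. Thus $k=(1-2Bt)^{-1/2}=e^{Bs}$. The function $u(t)=\cG_{k(t),x(t),\theta(t)}w(s(t))$ solves \eqref{main} if and only if
\begin{equation}\label{selfsim}
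\del_sw=F_\mu(w):=F(w)-B\Lambda w-2\del_xw-i(1+\mu^2)w .
\end{equation}
Let $I_\mu f(x)=\mu e^{-ix}f(\mu x)$, and denote the variable of $f$ by $y$. A direct computation gives
\begin{equation}\label{small}
\begin{split}
F_\mu(I_\mu f)=\mu^2I_\mu\big[&i(f''-f+|f|^2f)+Gf\\
&-\mu|f|^2f'+i\tau\mu(|f|^2)'f+i\nu\mu^2|f|^4f\big],
\end{split}
\end{equation}
where
\[
G=i\beta y-b\Lambda .
\]
Let $Q=\sqrt2\sech y$, so that $Q''-Q+Q^3=0$, $\int Q^2=4$ and $\int Q^2(Q')^2=16/15$.

\begin{proposition}\label{prop:profile}
There is $d>0$, and for small $\mu$ there are $\sigma=\sigma(\mu)$ and $W_\mu\in\cS$, smooth in $\mu$, with the following properties.
\begin{enumerate}
\item $\sigma=\frac{16}{15}\tau+O(\mu)$ and $\mu\sigma'(\mu)=O(1)$.
\item $(\mu\del_\mu)^j(W_\mu-Q)=O(\mu)$ in $\cS$ for $j=0,1,2$.
\item Put $U_\mu=I_\mu W_\mu$, $\cE_\mu=F_\mu(U_\mu)$ and $\delta=\delta(\mu)=e^{-d/(8\mu)}$. Then $\cE_\mu$ and $\del_\mu\cE_\mu$ are $O(\delta^2)$ in $\cS$.
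\end{enumerate}
\end{proposition}

\begin{proof}
We look for $W_\mu$ in the form
\[
W_\mu=\Phi\exp\Big(-\frac{ib}4y^2-\frac{i\mu}4\int_0^y\Phi^2\Big)
\]
with $\Phi$ real. The phase is chosen so that the mass flux vanishes. The bracket in \eqref{small} then equals $i$ times the phase factor times
\begin{equation}\label{ode}
\Phi''-\Phi+\Phi^3+\Big(\beta y+\frac{b^2y^2}4\Big)\Phi+\frac{\mu by}2\Phi^3+\Big(\frac3{16}+\nu\Big)\mu^2\Phi^5+2\tau\mu\Phi^2\Phi' .
\end{equation}
Let $\chi$ be smooth, with $\chi(z)=z$ for $|z|\le d$, $|\chi(z)|\le\min(|z|,2d)$, and $\chi'$ compactly supported. We replace $y$ in the coefficients of \eqref{ode} by $\chi(\mu y)/\mu$, and require the resulting expression to vanish.

Let $E^r$ be the space of real $f$ with $\cosh(y/2)f\in H^r$. The operator $L_+=-\del^2+1-3Q^2$ maps $E^2$ onto $E^0\cap\{Q'\}^\perp$, and its kernel is $\R Q'$. Since $\la yQ,Q'\ra=-2$, the map $(\psi,\sigma)\mapsto L_+\psi-\sigma yQ$ is an isomorphism from $(E^2\cap\{Q'\}^\perp)\times\R$ onto $E^0$. With $\Phi=Q+\mu\psi$, the truncated equation becomes
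\begin{equation}\label{fixed}
L_+\psi-\sigma yQ=2\tau Q^2Q'+\sigma\chi(\mu y)\psi+\mu N_\mu(\psi,\sigma).
\end{equation}
Here $N_\mu:E^2\times\R\to E^0$ is a polynomial map. Its coefficients, and their derivatives with respect to $\log\mu$, are bounded uniformly in $\mu$. Indeed, it depends on $\mu$ only through powers of $\mu$, the function $\chi(\mu y)$, and the exponentially small term $\mu^{-1}\sigma(\chi(\mu y)/\mu-y)Q$.

We fix $d$ small. For small $\mu$, the contraction principle gives a solution of \eqref{fixed} in a fixed ball. Differentiating \eqref{fixed} shows that $(\mu\del_\mu)^j(\psi,\sigma)$ is bounded. The differential equation then gives the same bounds in every $E^r$. Pairing \eqref{fixed} with $Q'$ and using $|\chi(\mu y)|\le\mu|y|$, we get $2\sigma=\frac{32}{15}\tau+O(\mu)$. This proves (1) and (2).

The expression \eqref{ode} vanishes for $|y|\le d/\mu$. Outside this interval, $\Phi$, $\del_\mu\Phi$ and their $y$-derivatives are $O(e^{-|y|/2})$. This gives (3).
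\end{proof}

In particular,
\begin{equation}\label{size}
\|U_\mu\|^2,\ \|\del_xU_\mu\|^2=4\mu+O(\mu^2),\qquad \|U_\mu\|_{H^r}\le C_r\sqrt\mu,\qquad \|U_\mu\|_{L^1}\le C .
\end{equation}

\subsection{The tangent vectors}
Let $\bL$ be the derivative of $F_\mu$ at $U=U_\mu$, and put
\[
\bZ_1=iU,\qquad \bZ_2=\del_xU,\qquad \bZ_3=\Lambda U,\qquad \bZ_4=\del_\mu U .
\]
The symmetries give $dF_U(iU)=iF(U)$, $dF_U(\del_xU)=\del_xF(U)$ and $dF_U(\Lambda U)=(\Lambda+2)F(U)$. Using these relations and differentiating $F_\mu(U_\mu)=\cE_\mu$ in $\mu$, we find, up to errors which are $O(\delta^2)$ in $\cS$,
\begin{equation}\label{tangent}
\begin{aligned}
\bL\bZ_1&=0,&\qquad \bL\bZ_3&=2B\bZ_3+2\bZ_2+2(1+\mu^2)\bZ_1,\\
\bL\bZ_2&=B\bZ_2,&\qquad \bL\bZ_4&=B'(\mu)\bZ_3+2\mu\bZ_1 .
\end{aligned}
\end{equation}
The matrix $\mathbf M$ of these relations is triangular, with bounded entries and diagonal $(0,B,2B,0)$. Hence, for fixed $S$ and small $\mu$,
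\begin{equation}\label{matrix}
\|e^{s\mathbf M}\|\le\mu^{-13}\qquad(0\le s\le S/B).
\end{equation}

The space spanned by the $I_\mu^{-1}\bZ_j$ also has the basis
\[
(Z_1,Z_2,Z_3,Z_4)=\big(iW,\ W',\ iyW-\mu\Lambda W,\ W+yW'+\mu\del_\mu W\big),
\]
where $W=W_\mu$. The change of basis and its inverse are $O(\mu^{-C})$. By Proposition \ref{prop:profile},
\begin{equation}\label{Zlimit}
(Z_1,Z_2,Z_3,Z_4)=(iQ,\ Q',\ iyQ,\ Q+yQ')+O(\mu)\quad\text{in }\cS .
\end{equation}

\section{The linearized flow}\label{sec:4}

The following proposition is the key estimate. During a time $S/B$ the scale $k$ grows by the factor $e^S$.

\begin{proposition}\label{prop:lin}
There is $C_1>0$ such that for every $S\ge1$ the following holds when $\mu$ is small enough, depending on $S$. Let $s_*\le S/B$, and let $\eps,f\in C([0,s_*];H^\infty)$ satisfy $\del_s\eps=\bL\eps+f$. Then $\eps(s)=\eps^\flat(s)+\sum_{j=1}^4a_j(s)\bZ_j$ with $a_j(s)\in\R$ and
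\begin{align*}
\|\eps^\flat(s)\|_Y&\le C_1e^{-Bs/8}\|\eps(0)\|_Y+\mu^{-C_1}\|f\|_{L^1H^1},\\
|a_j(s)|&\le\mu^{-C_1}\big(\|\eps(0)\|_Y+\|f\|_{L^1H^1}\big).
\end{align*}
\end{proposition}

In this section, constants written $C$ or $\lesssim$ do not depend on $S$. We work in the variable $y$. By \eqref{small} and Proposition \ref{prop:profile}, we have $\bL I_\mu=\mu^2I_\mu\cL$ with
\begin{equation}\label{Lsplit}
\cL-\cL_0-G\in\mu\cR^1 .
\end{equation}
Here $\cL_0(f_1+if_2)=L_-f_2-iL_+f_1$ for real $f_1,f_2$, and
\[
H=1-\del^2,\qquad L_-=H-Q^2,\qquad L_+=H-3Q^2 .
\]
The operator $G$ is skew-adjoint, and
\begin{equation}\label{commG}
[\Op(a),G]=\Op\big((\beta-b\xi)\del_\xi a+by\del_ya\big).
\end{equation}
The functions $v$ below satisfy $v,\ \del_sv-Gv\in C([0,s_*];H^\infty)$. For a self-adjoint $K\in\Psi^0$ we may therefore use the formula
\[
\frac d{ds}\la Kv,v\ra=\la[K,G]v,v\ra+2\la K(\del_sv-Gv),v\ra .
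\]

\subsection{Removing the potential}
Put $\Theta=\tanh y$, $V=\sech^2y=Q^2/2$ and
\[
A_-=\del^2+2\Theta\del+1,\qquad A_+=A_-+2V .
\]
Using $\Theta'=V=1-\Theta^2$ and $V'=-2\Theta V$, one checks that
\begin{align*}
A_-L_+=HA_+&=-\del^4-2\Theta\del^3-6V\del^2+(2+12V)\Theta\del+1-6V+12V^2,\\
A_+L_-=HA_-&=-\del^4-2\Theta\del^3-4V\del^2+(2+4V)\Theta\del+1,\\
A_+A_-^*=A_-A_+^*&=H^2 .
\end{align*}
The kernel of $A_-$ is spanned by $Q$ and $yQ$, and that of $A_+$ by $Q'$ and $Q+yQ'$. For real $f_1,f_2$ we define
\begin{align*}
\cT(f_1+if_2)&=H^{-1}A_+f_1+iH^{-1}A_-f_2,\\
\cJ(f_1+if_2)&=A_-^*H^{-1}f_1+iA_+^*H^{-1}f_2 .
\end{align*}
The identities above say that
\begin{equation}\label{inter}
\cT\cJ=I,\qquad \cT\cL_0=-iH\cT .
\end{equation}
Moreover, $\cT-\Op(a_0)$ and $\cJ-\Op(\bar a_0)$ belong to $\cR^{-2}$, where
\[
a_0=\frac{1-\xi^2+2i\Theta\xi}{1+\xi^2}\in\cA^0,\qquad \del_\xi a_0\in\cA^{-2},\qquad |a_0|^2=1-\frac{4V\xi^2}{(1+\xi^2)^2} .
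\]

By \eqref{inter}, $\cJ\cT$ is a projection onto the range of $\cJ$ along $\ker\cT$. The space $\ker\cT$ is spanned by the four limits in \eqref{Zlimit}. The orthogonal complement of the range of $\cJ$ is $\ker\cJ^*=i\ker\cT\subset\cS$. So for small $\mu$ there are $Z_j^*\in\ker\cJ^*$, bounded in $\cS$, with $\la Z_i,Z_j^*\ra=\delta_{ij}$. Every $f\in L^2$ can be written as
\begin{equation}\label{decomp}
f=\cJ\cT_\mu f+\sum_j\la f,Z_j^*\ra Z_j,\qquad \cT_\mu f:=\cT f-\sum_j\la f,Z_j^*\ra\cT Z_j .
\end{equation}
Note that $\cT_\mu Z_j=0$, and that $\cT Z_j=O(\mu)$ in $\cS$ by \eqref{Zlimit}.

\begin{lemma}\label{lem:conj}
There are a real symbol $h\in\cA^{-1}$ and an operator $R\in\cR^1$ such that
\[
\cT_\mu\cL\cJ=-iH+G+i\mu\Op(h)+\mu R .
\]
\end{lemma}

\begin{proof}
Since $\cT Z_j=O(\mu)$, we have $(\cT_\mu-\cT)\cL\cJ\in\mu\cR^1$. By \eqref{Lsplit} and \eqref{inter},
\[
\cT\cL\cJ\equiv-iH+G+[\cT,G]\cJ\pmod{\mu\cR^1}.
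\]
The commutator of $G$ with an element of $\cR^{-2}$ lies in $\mu\cR^{-1}$. So \eqref{commG} and \eqref{calc} give
\[
[\cT,G]\cJ\equiv\Op\big((\beta-b\xi)\bar a_0\del_\xi a_0\big)\pmod{\mu\cR^1}.
\]
The real part $\frac12\del_\xi|a_0|^2$ of $\bar a_0\del_\xi a_0$ decays rapidly in $y$, so it contributes to $\mu R$. We take $h=\sigma(1-\mu\xi)\im(\bar a_0\del_\xi a_0)$.
\end{proof}

\subsection{Local decay produced by the acceleration}

\begin{lemma}\label{lem:decay}
Let $h\in\cA^{-1}$ be real, and let $S\ge1$ and $\eta>0$. Suppose that
\[
\del_sv=(-iH+G+i\mu\Op(h))v+g+f\qquad\text{on }[0,s_*],\quad s_*\le S/b .
\]
Put
\[
N=\sup_s\|v\|,\quad \cX^2=\mu\int\|v\|_\loc^2\,ds,\quad \Gamma^2=\frac1\mu\int\|g\|_*^2\,ds,\quad \mathcal F=\int\|f\|\,ds .
\]
If $\mu$ is small enough, depending on $S$ and $\eta$, then
\begin{equation}\label{decay}
\cX\le\eta\,(\|v(0)\|+\Gamma+\mathcal F),\qquad N\le2\|v(0)\|+\eta\Gamma+3\mathcal F .
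\end{equation}
If in addition $h=g=f=0$ and $\hat v(s)$ is supported in $\{\xi\ge1/(2\mu)\}$ for all $s$, then
\begin{equation}\label{fast}
\int\|v\|_\loc^2\,ds\le C_S\|v(0)\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $q(s)=\|\la D\ra^{-1}v\|^2$, $e(s)=\|g\|_*\|v\|_\loc+\|f\|\|v\|$ and $\mathcal D=N^2+\cX^2+\Gamma^2+\mathcal F^2$. Note that
\[
\int e\,ds\le\Gamma\cX+\mathcal FN,\qquad \mu^2\int\|v\|^2ds\le C_SN^2 .
\]
By \eqref{calc}, the self-adjoint part of $i\Op(h)$ lies in $\cR^{-2}$. Hence
\begin{equation}\label{energy}
N^2\le\|v(0)\|^2+C\cX^2+2\Gamma\cX+2\mathcal FN .
\end{equation}

\emph{Step 1: drift in frequency.} Let $J_1=\la\arctan(D)v,v\ra$. The self-adjoint part of $i\arctan(D)\Op(h)$ also lies in $\cR^{-2}$. By \eqref{commG},
\[
J_1'\ge\beta q-b\|v\|^2-C\mu\|v\|_\loc^2-Ce .
\]
Since $\beta\sim\mu$, integration gives
\begin{equation}\label{drift}
\mu\int q\,ds\le C_S\mathcal D .
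\end{equation}

\emph{Step 2: a wide virial weight.} Let $L$ be large, $\tilde v=\la D\ra^{-1/2}v$, $\varphi=\arctan(y/L)$, and
\[
p_0=\int\la y/L\ra^{-2}|\tilde v|^2dy,\qquad p_1=\int\la y/L\ra^{-2}|\del_y\tilde v|^2dy .
\]
We write $\tilde v=H^{-1}\tilde v-\del H^{-1}\del\tilde v$. The kernel of $\del H^{-1}$ decays exponentially, so $p_0\lesssim q+p_1$ uniformly in $L$. Next,
\[
\|v\|_\loc^2\lesssim\int\la y\ra^{-2}(|\tilde v|^2+|\del_y\tilde v|^2)\,dy,\qquad
\sup_{|y|\le L}|\tilde v|^2\lesssim L^{-1}p_0+Lp_1 .
\]
Since $\la y\ra^{-2}\lesssim L^{-2}\la y/L\ra^{-2}$ for $|y|\ge L$, we obtain
\begin{equation}\label{poincare}
\|v\|_\loc^2\lesssim Lp_1+L^{-1}q .
\end{equation}

Let $J_2=\int\varphi\im(\bar{\tilde v}\del_y\tilde v)\,dy$. Then $J_2=\la Kv,v\ra$ for a self-adjoint $K\in\Psi^0$ which depends on $L$. The contribution of $-iH$ to $J_2'$ is
\[
2\int\varphi'|\del_y\tilde v|^2dy-\frac12\int\varphi'''|\tilde v|^2dy\ge\frac2Lp_1-\frac C{L^3}p_0\ge\frac1Lp_1-\frac C{L^3}q .
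\]
By \eqref{commG}, $[K,G]\in\mu\Psi^{-1}+\mu^2\Psi^0$. Also $K\Op(h)\in\Psi^{-1}$. So the other terms in $J_2'$ are bounded by $C_L(\mu\|\tilde v\|^2+\mu^2\|v\|^2+e)$. Together with \eqref{poincare}, this gives
\begin{equation}\label{virial}
\int\|v\|_\loc^2\,ds\le\frac CL\int q\,ds+C_{L,S}\Big(N^2+\mu\int\|\tilde v\|^2ds+\int e\,ds\Big).
\end{equation}

\emph{Step 3: conclusion.} Since $\|\tilde v\|^2\le q^{1/2}\|v\|$, the estimate \eqref{drift} yields
\[
\mu^2\int\|\tilde v\|^2ds\le\mu^{1/2}\Big(\mu\int q\,ds\Big)^{1/2}\Big(\mu^2\int\|v\|^2ds\Big)^{1/2}\le C_S\mu^{1/2}\mathcal D .
\]
Multiplying \eqref{virial} by $\mu$, we get
\[
\cX^2\le\big(C_SL^{-1}+C_{L,S}\,\mu^{1/2}\big)\mathcal D .
\]
We choose first $L$ large and then $\mu$ small. This gives $\cX\le\eta'(N+\Gamma+\mathcal F)$ with $\eta'$ as small as we like. Inserting this in \eqref{energy}, we obtain \eqref{decay}.

In the situation of \eqref{fast} we have $N=\|v(0)\|$, $e=0$, $q\lesssim\mu^2N^2$ and $\|\tilde v\|^2\lesssim\mu N^2$. So \eqref{fast} follows from \eqref{virial} with a fixed $L$.
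\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}
\emph{Step 1: rescaling.} We replace $\eps(s)$ by $I_\mu\eps(\mu^2s)$ and $f(s)$ by $\mu^2I_\mu f(\mu^2s)$. The equation becomes $\del_s\eps=\cL\eps+f$ on an interval $[0,s_*]$ with $s_*\le S/b$. The original frequency is now the operator
\[
\Xi=\mu D-1,\qquad [\Xi,G]=-b\,\Xi .
\]
Up to the common factor $\mu^{1/2}$, the norms $Y$ and $H^1$ become
\[
\|\eps\|_{\tilde Y}=\big\||\Xi|^{1/8}\eps\big\|+\|\Xi\eps\|\qquad\text{and}\qquad\|f\|+\|\Xi f\| .
\]
We put $n=\|\eps(0)\|_{\tilde Y}$ and $\mathcal F_0=\int(\|f\|+\|\Xi f\|)\,ds$.

\emph{Step 2: the low frequencies.} The norm $\tilde Y$ does not control the $L^2$ norm near $\Xi=0$, so we treat this part separately. Let $z$ solve
\[
\del_sz=(-iH+G)z,\qquad z(0)=\mathbf 1_{\{|\Xi|\le1/2\}}\eps(0).
\]
For any multiplier $\phi$ we have $\|\phi(\Xi)z(s)\|=\|\phi(e^{-bs}\Xi)z(0)\|$. Hence
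\begin{equation}\label{zdecay}
\|z(s)\|_{\tilde Y}\le e^{-bs/8}n ,
\end{equation}
and $\hat z(s)$ is supported in $\{1/2\le\mu\xi\le3/2\}$. We claim that
\begin{equation}\label{zloc}
\mu\int\|z\|_\loc^2\,ds\le C_Sn^2 .
\end{equation}
Split $z=z_1+z_2$, where $z_1(0)$ is the part of $z(0)$ with $|\Xi|\le\mu^4$. Then $\|z_2(0)\|\le\mu^{-1/2}n$, so \eqref{fast} gives the claim for $z_2$. For $z_1$, the Cauchy--Schwarz inequality gives
\[
\|\hat z_1(s)\|_{L^1}\le n\Big(\int_{|\mu\xi-1|\le\mu^4}|\mu\xi-1|^{-1/4}d\xi\Big)^{1/2}\lesssim\mu n .
\]
Thus $\|z_1\|_\loc^2\lesssim\mu n^2$. Since $s_*\le C_S\mu^{-2}$, the claim follows.

Let $\cV=\cL+iH-G$. By \eqref{Lsplit}, $\cV\in\cR^0+\mu\cR^1$. Choose $\chi_1\in C_c^\infty((0,2))$ equal to $1$ on $[1/2,3/2]$. Then $z=\chi_1(\mu D)z$, and $\chi_1(\mu D)$ belongs to both $\Psi^0$ and $\mu\Psi^1$. Therefore
\[
\cT_\mu\cV z=\mu R'z\quad\text{with }R'\in\cR^1,\qquad \|\Xi z\|_\loc\lesssim\|z\|_\loc .
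\]

\emph{Step 3: the remainder.} By \eqref{decomp}, we may write
\[
\eps-z=\cJ v+\sum_j\alpha_jZ_j,\qquad v=\cT_\mu(\eps-z),\qquad \alpha_j=\la\eps-z,Z_j^*\ra .
\]
Since $\eps(0)-z(0)$ has frequencies $|\Xi|\ge1/2$, we have
\[
\|v(0)\|+\|\Xi v(0)\|+|\alpha(0)|\lesssim n .
\]
By \eqref{tangent}, $\cL Z_j$ lies in the span of the $Z_i$, up to an error $e_j$ which is $O(\mu^{-C}\delta^2)$ in $\cS$. Lemma \ref{lem:conj} gives
\[
\del_sv=(-iH+G+i\mu\Op(h))v+g+f_1,
\]
where
\[
g=\mu(Rv+R'z),\qquad f_1=\cT_\mu\Big(f+\sum_j\alpha_je_j\Big).
\]
The function $v_1=e^{bs}\Xi v$ solves the same equation, with $g$ and $f_1$ replaced by
\[
g_1=e^{bs}\big(\Xi g+i\mu[\Xi,\Op(h)]v\big)\qquad\text{and}\qquad e^{bs}\Xi f_1 .
\]
For $R\in\cR^1$ we have $\|\Xi Rv\|_*\lesssim\|v\|_\loc+\|\Xi v\|_\loc$, because $\mu D=\Xi+1$. Also $[\Xi,\Op(h)]\in\mu\cR^{-1}$. Hence
\[
\|g\|_*+\|g_1\|_*\le C_S\,\mu\,(\|v\|_\loc+\|v_1\|_\loc+\|z\|_\loc).
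\]

We apply Lemma \ref{lem:decay} to $v$ and to $v_1$. Let $N,\cX,\Gamma,\mathcal F$ now denote the sums of the corresponding quantities for the two functions. By \eqref{zloc}, $\Gamma\le C_S(\cX+n)$. Taking $\eta$ small, depending on $S$, we absorb $\cX$ and obtain
\begin{equation}\label{vbound}
N\le Cn+C_S\mathcal F,\qquad \mathcal F\le C_S\mathcal F_0+\delta\sup_s|\alpha(s)| .
\end{equation}
The constant in front of $n$ does not depend on $S$.

\emph{Step 4: the coefficients.} Pair the equation for $\eps-z$ with $Z_j^*$. The vector $\alpha$ solves the linear system given by \eqref{tangent}, written in the basis $Z_j$ and in the new time, with the source
\[
\Big\la\cL\cJ v+\cV z+f+\sum_i\alpha_ie_i,\ Z_j^*\Big\ra .
\]
By \eqref{matrix}, \eqref{zloc} and \eqref{vbound}, for small $\mu$,
\[
\sup_s|\alpha|\le\mu^{-C}\big(n+\mathcal F_0+\delta\sup_s|\alpha|\big).
\]
The last term can be absorbed. Returning to the basis $\bZ_j$, we get the bound for $a_j$. Then \eqref{vbound} becomes
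\[
\|v(s)\|+e^{bs}\|\Xi v(s)\|\lesssim n_1:=n+C_S\mathcal F_0 .
\]

The commutator $[\Xi,\cJ]=\mu[D,\cJ]$ has norm $O(\mu)$ on $L^2$. So for $\mu\le e^{-S}$,
\[
\|\cJ v\|\lesssim n_1,\qquad \|\Xi\cJ v\|\lesssim e^{-bs}n_1 .
\]
By interpolation, $\|\cJ v\|_{\tilde Y}\lesssim e^{-bs/8}n_1$. We put $\eps^\flat=z+\cJ v$ and use \eqref{zdecay}. This completes the proof. \qed

\section{Blow-up}\label{sec:5}

We fix $S\ge1$ so that $C_1e^{-S/8}\le\frac14$ and $C_0e^{-4S}\le\frac14$. Constants may now depend on $S$. We say that $w\in H^\infty$ is \emph{$\mu$-close} if
\[
\|w-U_\mu\|_Y\le\delta(\mu),\qquad \|\del_x^4w\|\le\mu^{-5},\qquad M(w)\le1 .
\]
We do not require $w-U_\mu$ to be small in $L^2$ compared with $U_\mu$. This leaves room for the old radiation.

\subsection{One step}

\begin{proposition}\label{prop:step}
There is $\mu_*>0$ with the following property. Let $\mu\le\mu_*$, and let $u(0)$ be $\mu$-close. Then the solution exists up to the time $t_1=(1-e^{-2S})/(2B)$. With the parameters \eqref{param},
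\[
u(t)=\cG_{k(t),x(t),\theta(t)}(U_\mu+\eps),\qquad \|\eps\|_Y\le\delta^{5/6}\qquad(0\le t\le t_1).
\]
Moreover $u(t_1)=\cG_{k',x',\theta'}w'$, where $w'$ is $\mu'$-close and
\begin{equation}\label{jump}
|\mu'-\mu|+|k'-e^S|+|x'-x(t_1)|\le\delta^{1/2} .
\end{equation}
\end{proposition}

\begin{proof}
The time $t_1$ corresponds to $s=S/B$. By \eqref{selfsim},
\[
\del_s\eps=\bL\eps+\cE_\mu+\mathcal N(\eps),
\]
where $\mathcal N(\eps)$ collects the terms which are at least quadratic in $\eps$. Let $[0,s_*]\subset[0,S/B]$ be an interval on which the solution exists and
\begin{equation}\label{boot}
\|\eps\|_Y\le\delta^{5/6},\qquad \|\del_x^4(U_\mu+\eps)\|\le\mu^{-6} .
\end{equation}
We improve both bounds.

Mass conservation gives $\|\eps\|\le2$. Interpolating between $\del_x\eps$ and $\del_x^4\eps$, we get
\[
\|\del_x^2\eps\|\lesssim\delta^{5/9}\mu^{-2},\qquad \|\del_x^3\eps\|\le1 .
\]
Since $k(t)\le e^S$, the norm $\|u(t)\|_{H^3}$ is bounded independently of $\mu$. Also $t_1\lesssim\mu^{-4}$. So Lemma \ref{lem:top} gives $\|\del_x^4u(t)\|\le2C_0\mu^{-5}$ for small $\mu$, that is,
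\begin{equation}\label{top}
\|\del_x^4(U_\mu+\eps(s))\|\le2C_0e^{-4Bs}\mu^{-5} .
\end{equation}

Each term of $\mathcal N(\eps)$ contains at most one derivative. Hence
\[
\|\mathcal N(\eps)\|_{H^1}\lesssim(\|\eps\|_{L^\infty}+\|\del_x\eps\|_{H^1})^2\lesssim\mu^{-4}\delta^{10/9} .
\]
The source $f=\cE_\mu+\mathcal N(\eps)$ therefore satisfies $\|f\|_{L^1H^1}\lesssim\mu^{-8}\delta^{10/9}$. Any positive power of $\delta$ is smaller than any power of $\mu$, so Proposition \ref{prop:lin} gives
\begin{equation}\label{after}
\eps=\eps^\flat+\sum_ja_j\bZ_j,\qquad \|\eps^\flat(s)\|_Y\le\Big(C_1e^{-Bs/8}+\frac1{12}\Big)\delta,\qquad |a_j|\le\mu^{-C}\delta .
\end{equation}
The estimates \eqref{top} and \eqref{after} strictly improve \eqref{boot}. By continuity and the continuation criterion of Section \ref{sec:2}, all these bounds hold up to $s=S/B$.

At this final time $\|\eps^\flat\|_Y\le\delta/3$, and the right side of \eqref{top} is at most $\mu^{-5}/2$. Put $\mu'=\mu+a_4$ and $\cG'=\cG_{\exp(a_3),-a_2,a_1}$. By Taylor's formula and Proposition \ref{prop:profile},
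\[
\Big\|\cG'U_{\mu'}-U_\mu-\sum_ja_j\bZ_j\Big\|_{H^1}\le\mu^{-C}\delta^2 .
\]
Thus $\|U_\mu+\eps-\cG'U_{\mu'}\|_Y\le\delta/2$. We set $w'=(\cG')^{-1}(U_\mu+\eps)$. The numbers $e^{a_3}$, $\mu'/\mu$ and $\delta(\mu')/\delta(\mu)$ are all $1+O(\mu^{-C}\delta)$. Hence $w'$ is $\mu'$-close, and \eqref{jump} holds.
\end{proof}

\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:2}}
Let $m$ be small. By \eqref{size} and continuity, there is $\mu_0=\frac m4(1+O(m))$ with $M(U_{\mu_0})=m$. We take $U=U_{\mu_0}$ and $c_0=d$. Then $u_0$ is $\mu_0$-close, and $M(u_0)=m(1+O(m))$.

We first observe that the parameter $\mu$ cannot become large. If $w$ is $\mu$-close with $\mu\le2\mu_*$, then by \eqref{size}
\[
M(w)\ge\|U_\mu\|^2-2\|U_\mu\|_{L^1}\|w-U_\mu\|_{L^\infty}\ge3\mu ,
\]
after decreasing $\mu_*$ if necessary. So if $M(w)=M(u_0)$, then $\mu\le m/2\le\mu_*$.

By the symmetries of the equation, we can therefore apply Proposition \ref{prop:step} infinitely many times. We obtain times $0=t_0<t_1<\cdots$ and parameters $\mu_j\le m/2$, $k_j$, $x_j$, $\theta_j$, with $k_0=1$, such that $\cG_{k_j,x_j,\theta_j}^{-1}u(t_j)$ is $\mu_j$-close. With $B_j=B(\mu_j)$ and $\delta_j=\delta(\mu_j)$,
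\[
t_{j+1}-t_j=\frac{1-e^{-2S}}{2B_jk_j^2},\qquad |\mu_{j+1}-\mu_j|+\Big|\frac{k_{j+1}}{k_j}-e^S\Big|\le\delta_j^{1/2} .
\]
On $[t_j,t_{j+1})$ we put $\mu(t)=\mu_j$ and $k(t)^{-2}=k_j^{-2}-2B_j(t-t_j)$. We define $x(t)$ and $\theta(t)$ by \eqref{param}, starting from $x_j$ and $\theta_j$. Proposition \ref{prop:step} gives the decomposition in Theorem \ref{thm:2}.

The ratio of two consecutive lengths $t_{j+1}-t_j$ is $e^{-2S}(1+O(m))$, uniformly in $j$. Hence $T=\lim t_j$ is finite. Summing the geometric series gives
\[
T-t=\frac{1+O(m)}{2B(\mu(t))\,k(t)^2} .
\]
Since $B=\frac{16}{15}\tau\mu^4(1+O(\mu))$, this is the first relation in \eqref{law}. At $t=0$ it gives \eqref{time}. In the $j$th step the center moves by $O(B_j^{-1}k_j^{-1})$. These quantities also decay geometrically, so $x(t)$ converges.

Let $\phi(\mu)=\delta(\mu)^{-1/4}=e^{d/(32\mu)}$. Then
\[
|\phi(\mu_{j+1})-\phi(\mu_j)|\lesssim\mu_j^{-2}\delta_j^{1/4},
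\]
which is at most $1$ for small $m$. So $\phi(\mu_j)\le\phi(\mu_0)+j$, and
\[
\frac1{\mu_j}\lesssim\frac1m+\log(1+j).
\]
Since $T-t_{j+1}\le\frac12(T-t_j)$, we have $2^j\le T/(T-t)$ for $t\ge t_j$. This proves the second relation in \eqref{law}.

Finally, \eqref{size} and \eqref{law} give
\[
\|\del_xu(t)\|^2=4\mu k^2(1+O(m))=\frac{15\,(1+O(m))}{8\tau\mu(t)^3\,(T-t)} .
\]
The two bounds for $\mu(t)$ now yield \eqref{rate}. In particular, $T$ is the maximal time of existence. \qed

\subsection{Proof of Theorem \ref{thm:3}}\label{sec:5.3}
If $\lambda_1$ and $\lambda_2$ are real, then (1) follows from the conservation of energy and the local theory in $H^1$; see \cite{O96}.

Otherwise, write $\lambda_j=\alpha_j-i\tau_0$ with $\alpha_j\in\R$ and $\tau_0\ne0$. The imaginary parts contribute the real potential $\tau_0\del_x(|u|^2)$ to \eqref{general}. This potential does not enter the continuity equation for $|u|^2$, and it is unchanged by the gauge transformation
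\[
u\mapsto u\exp\Big(ia\int_{-\infty}^x|u|^2dy\Big),\qquad a\in\R .
\]
As in the case $\tau_0=0$, this transformation replaces $\alpha_j$ by $\alpha_j-2a$ and $\nu$ by another real number. It preserves the mass and the space $H^\infty$. By the Gagliardo--Nirenberg inequality, it changes $\|\del_xu\|$ by at most a factor depending on the mass.

We take $a=\alpha_2/2$ and put $\alpha=\alpha_1-\alpha_2\ne0$. We multiply the unknown by $|\alpha|^{1/2}$, and we replace $x$ by $-x$ if $\alpha<0$. The result is \eqref{main} with $\tau=\tau_0/\alpha$. If $\tau<0$, we apply $u\mapsto\bar u(-t,-x)$. Theorem \ref{thm:1} then shows that (1) fails. \qed

\appendix
\section{The highest derivative}\label{sec:A}

We prove Lemma \ref{lem:top}. Put $\rho=|u|^2$, $w=\del_x^{r-1}u$ and $z=\del_x^ru$. Implicit constants depend on $r$ and $K$. We denote by $P_j$ polynomials in $u,\bar u,u_x,\bar u_x$ without constant or linear terms. Since $r\ge4$, differentiation of the equation gives
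\begin{align*}
z_t&=iz_{xx}+(i\tau-1)\rho z_x+i\tau u^2\bar z_x+P_1z+P_2\bar z+O_{L^2}(1),\\
w_t&=iw_{xx}+(i\tau-1)\rho z+i\tau u^2\bar z+O_{L^2}(1).
\end{align*}

Let $\omega=\exp(\tau\int_{-\infty}^x\rho\,dy)$, so that $1\le\omega\le e^\tau$. The continuity equation gives
\[
\omega_x=\tau\rho\omega,\qquad \omega_t=-\tau\big(2\im(\bar uu_x)+\tfrac12\rho^2\big)\omega .
\]
In the derivative of $\int\omega|z|^2$, the term $iz_{xx}$ contributes $2\int\omega_x\im(\bar zz_x)$. This cancels the contribution of $i\tau\rho z_x$. The other first order terms involve $\del_x|z|^2$ and $\del_x\bar z^2$, and we integrate them by parts. We find, with $P_3$ real,
\begin{equation}\label{A1}
\frac d{dt}\int\omega|z|^2=\int\omega P_3|z|^2+\re\int\omega P_4\bar z^2+O(\|z\|).
\end{equation}

To remove the first term, let $\psi=-\frac\omega2\int_{-\infty}^xP_3\,dy$. Then $2\psi_x-2\tau\rho\psi=-\omega P_3$. Since $u$ is bounded in $H^3$, the functions $P_3$ and $\del_tP_3$ are bounded in $L^1$. It follows that $\psi$, $\psi_x$, $\psi_{xx}$ and $\psi_t$ are bounded in $L^\infty$. Hence
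\begin{equation}\label{A2}
\begin{split}
\frac d{dt}\int\psi\im(\bar wz)&=\int\psi_t\im(\bar wz)+\im\int\bar w_t(2\psi z+\psi_xw)\\
&=-\int\omega P_3|z|^2-2\tau\re\int\psi u^2\bar z^2+O(1+\|z\|).
\end{split}
\end{equation}

Next, let $\zeta=\frac i2(\omega P_4-2\tau\psi u^2)$. Then $\zeta$ and $\zeta_x$ are bounded in $L^\infty$, and $\zeta_t$ is bounded in $L^2$. Using $\|w\|_{L^\infty}\lesssim1+\|z\|$, we get
\begin{equation}\label{A3}
\frac d{dt}\re\int\zeta\bar w^2=2\re\int i\zeta\bar z^2+O(1+\|z\|).
\end{equation}

The terms quadratic in $z$ cancel in the sum of \eqref{A1}, \eqref{A2} and \eqref{A3}. For a large constant $C'$, the quantity
\[
E=C'+\int\omega|z|^2+\int\psi\im(\bar wz)+\re\int\zeta\bar w^2
\]
therefore satisfies
\[
1+\tfrac12\|z\|^2\le E\le2e^\tau\|z\|^2+2C',\qquad |E'|\lesssim\sqrt E .
\]
Integrating the last inequality proves the lemma. \qed

\begin{thebibliography}{99}

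\bibitem{BP22} H. Bahouri and G. Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation}, Invent. Math. \textbf{229} (2022).

\bibitem{BP26} H. Bahouri and G. Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation on the circle}, arXiv:2609.10005.

\bibitem{CGNT07} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007).

\bibitem{D94} S. Doi, \emph{On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions}, J. Math. Kyoto Univ. \textbf{34} (1994).

\bibitem{FCP10} M. Fac\~ao, M. I. Carvalho and D. F. Parker, \emph{Soliton self-frequency shift: self-similar solutions and their stability}, Phys. Rev. E \textbf{81} (2010).

\bibitem{FHI17} N. Fukaya, M. Hayashi and T. Inui, \emph{A sufficient condition for global existence of solutions to a generalized derivative nonlinear Schr\"odinger equation}, Anal. PDE \textbf{10} (2017).

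\bibitem{GB90} L. Gagnon and P. A. B\'elanger, \emph{Soliton self-frequency shift versus Galilean-like symmetry}, Opt. Lett. \textbf{15} (1990).

\bibitem{G86} J. P. Gordon, \emph{Theory of the soliton self-frequency shift}, Opt. Lett. \textbf{11} (1986).

\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume and M. Vi\c{s}an, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$}, arXiv:2204.12548.

\bibitem{H19} M. Hayashi, \emph{Long-period limit of exact periodic traveling wave solutions for the derivative nonlinear Schr\"odinger equation}, arXiv:1803.03774.

\bibitem{H21} M. Hayashi, \emph{Potential well theory for the derivative nonlinear Schr\"odinger equation}, Anal. PDE \textbf{14} (2021).

\bibitem{HO92} N. Hayashi and T. Ozawa, \emph{On the derivative nonlinear Schr\"odinger equation}, Phys. D \textbf{55} (1992).

\bibitem{HO94} N. Hayashi and T. Ozawa, \emph{Remarks on nonlinear Schr\"odinger equations in one space dimension}, Differential Integral Equations \textbf{7} (1994).

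\bibitem{IT24} M. Ifrim and D. Tataru, \emph{Long time solutions for 1D cubic dispersive equations, Part II: the focusing case}, Vietnam J. Math. \textbf{52} (2024).

\bibitem{JLPS20} R. Jenkins, J. Liu, P. Perry and C. Sulem, \emph{Global existence for the derivative nonlinear Schr\"odinger equation with arbitrary spectral singularities}, Anal. PDE \textbf{13} (2020).

\bibitem{K90} D. J. Kaup, \emph{Perturbation theory for solitons in optical fibers}, Phys. Rev. A \textbf{42} (1990).

\bibitem{KN78} D. J. Kaup and A. C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. \textbf{19} (1978).

\bibitem{KPV93} C. E. Kenig, G. Ponce and L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993).

\bibitem{KPV98} C. E. Kenig, G. Ponce and L. Vega, \emph{Smoothing effects and local existence theory for the generalized nonlinear Schr\"odinger equations}, Invent. Math. \textbf{134} (1998).

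\bibitem{KH87} Y. Kodama and A. Hasegawa, \emph{Nonlinear pulse propagation in a monomode dielectric guide}, IEEE J. Quantum Electron. \textbf{23} (1987).

\bibitem{LS16} C. Li and H. Sunagawa, \emph{On Schr\"odinger systems with cubic dissipative nonlinearities of derivative type}, Nonlinearity \textbf{29} (2016).

\bibitem{Ma22} Y. Martel, \emph{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, Probab. Math. Phys. \textbf{3} (2022).

\bibitem{MR06} F. Merle and P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{MRS10} F. Merle, P. Rapha\"el and J. Szeftel, \emph{Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{MOMT76} K. Mio, T. Ogino, K. Minami and S. Takeda, \emph{Modified nonlinear Schr\"odinger equation for Alfv\'en waves propagating along the magnetic field in cold plasmas}, J. Phys. Soc. Japan \textbf{41} (1976).

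\bibitem{NR10} F. Nicola and L. Rodino, \emph{Global Pseudo-Differential Calculus on Euclidean Spaces}, Birkh\"auser, 2010.

\bibitem{O96} T. Ozawa, \emph{On the nonlinear Schr\"odinger equations of derivative type}, Indiana Univ. Math. J. \textbf{45} (1996).

\bibitem{P01} G. Perelman, \emph{On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation}, Ann. Henri Poincar\'e \textbf{2} (2001).

\bibitem{PTV17} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE \textbf{10} (2017).

\bibitem{SWY26} J. Shen, Y. Wu and C. Yang, \emph{Orbital stability of solitary wave solutions of the derivative nonlinear Schr\"odinger equation in the endpoint case}, arXiv:2610.15507.

\bibitem{Tan04} S. B. Tan, \emph{Blow-up solutions for mixed nonlinear Schr\"odinger equations}, Acta Math. Sin. (Engl. Ser.) \textbf{20} (2004).

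\bibitem{W82} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1982/83).

\bibitem{Wu13} Y. Wu, \emph{Global well-posedness for the nonlinear Schr\"odinger equation with derivative in energy space}, Anal. PDE \textbf{6} (2013).

\bibitem{Wu15} Y. Wu, \emph{Global well-posedness on the derivative nonlinear Schr\"odinger equation}, Anal. PDE \textbf{8} (2015).

\end{thebibliography}

\end{document}
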